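# The diameter of lattice polytopes: order of growth and failure of the zonotope conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\delta(d,k)$ be the largest graph diameter of a polytope with vertices in $\{0,\dots,k\}^d$. We prove that $\delta(d,k)$ has order $d\,k^{d/(d+1)}$. This holds up to powers of $\log d$ for all $d\ge2$ and $k\ge1$, and up to absolute constants when $k$ is large in terms of $d$. Deza, Manoussakis and Onn conjectured that $\delta(d,k)$ is attained by a zonotope and is at most $\lfloor (k+1)d/2\rfloor$. We disprove both assertions. We also prove $\delta(d,k)\le(13k+2)d/15$.

## 1. Introduction

A *lattice $(d,k)$-polytope* is a polytope with vertices in $\{0,\dots,k\}^d$. The largest diameter of the graph of such a polytope is denoted by $\delta(d,k)$.

**Known upper bounds.** Naddef [16] proved $\delta(d,1)=d$, and Kleinschmidt and Onn [15] proved $\delta(d,k)\le kd$. Del Pia and Michini [8] improved this to $kd-\lceil d/2\rceil$ for $k\ge2$. The best previous bound is due to Deza and Pournin [11]:
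$$\delta(d,k)\le kd-\lceil 2d/3\rceil-(k-3)\qquad(k\ge3),$$
with a further saving of one when $k\geq4$. These bounds are linear in $k$, even for $d=3$.

**Known lower bounds.** In the plane, $\delta(2,k)$ has order $k^{2/3}$ [1, 3, 17]. In higher dimensions the best constructions were zonotopes. Deza, Manoussakis and Onn [10] showed that $\delta(d,k)\ge\lfloor (k+1)d/2\rfloor$ for $k<2d$. Let $\delta_z(d,k)$ be the largest diameter of a lattice zonotope in $[0,k]^d$. Deza, Pournin and Sukegawa [13] showed that, for fixed $d\geq2$, the ratio $\delta_z(d,k)/k^{d/(d+1)}$ has a positive limit. Deza and Pournin [12] determined $\delta_z$ exactly.

**Conjecture** ([10]; Conjecture 1.3 in the arXiv version of [11]). *The diameter $\delta(d,k)$ is attained by a zonotope and is at most $\lfloor (k+1)d/2\rfloor$.*

The conjecture holds for $d=2$, for $k\le2$, and in several further small cases [6, 9, 11].

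**New results.** All constants implied by $O$, $\lesssim$ and $\asymp$ are absolute. In particular, they do not depend on $d$.

**Theorem 1.** *For all $d\ge2$ and $k\ge1$,*
$$\frac{d}{\log d}\,k^{d/(d+1)}\ \lesssim\ \delta(d,k)\ \lesssim\ d\sqrt{\log d}\ k^{d/(d+1)}.$$
*If $k\ge2^{d^3}$, then $\delta(d,k)\asymp d\,k^{d/(d+1)}$.*

Thus $\delta(d,k)$ has order exactly $k^{d/(d+1)}$ in each fixed dimension. On the other hand, the bound $kd$ is tight up to a factor $O(\log d)$ for all $k\le2^d$. Zonotopes give the right exponent of $k$ but the wrong dependence on $d$.

**Corollary 2.** *If $k\ge9^{d+1}$, then $\delta(d,k)/\delta_z(d,k)\gtrsim d/\log d$. If also $k\ge2^{d^3}$, the ratio is $\gtrsim d$.*

The numerical half of the conjecture fails as well.

**Theorem 3.** *We have $\delta(67,34)\ge1173$, whereas the conjectured bound is $1172$. Moreover, for every $k\ge34$,*
$$\lim_{d\to\infty}\frac{\delta(d,k)}d\ \ge\ \frac{k+1}2+\frac1{134}\left\lfloor\frac{k-1}{33}\right\rfloor .$$

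The limit exists because taking products makes $\delta$ superadditive in $d$. Our last result lowers the leading constant of the Kleinschmidt–Onn bound, and shows that a counterexample to the numerical bound must exploit parity.

**Theorem 4.** *For all $d$ and $k$, we have $\delta(d,k)\le(13k+2)d/15$. If every edge vector of a lattice $(d,k)$-polytope is axis-parallel or has even coordinate sum, then its diameter is at most $\lfloor (k+1)d/2\rfloor$.*

Our upper bounds follow the optimal vertex as the objective moves, as in the shadow simplex method. Routing through a random objective is an idea used by Dadush and Hähnle [7]. Bounding random shadows by the size of the polytope goes back to Kelner and Spielman [14]; see also [2]. Black and Criado [5] used that idea to show that a uniformly random shadow of a lattice $(d,k)$-polytope has $O(kd)$ vertices in expectation. Monotone diameters behave very differently: Black [4] showed that they can be exponential already for $k=3$.

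## 2. Preliminaries

Throughout, $K=k^{d/(d+1)}$, the $e_i$ are the unit vectors, and $\mathbf 1$ is the all-ones vector. For a polytope $P$, let $P^c$ be the face maximizing $x\mapsto c\cdot x$. When this face is a vertex, we call it $x(c)$.

**Walks from curves.** Consider the hyperplanes $(x-y)^\perp$, where $x\ne y$ are vertices of $P$. Call a polygonal curve $\gamma$ *generic* if its corners and endpoints avoid these hyperplanes and it never meets two distinct ones at the same point. Almost every translate of a polygonal curve or ray is generic.

Along a generic curve, $x(\gamma(t))$ traces a walk in the graph of $P$. We identify a *step* of this walk with the vector $z$ from the old vertex to the new one. At the time $t$ of the step,
$$\gamma(t)\cdot z=0\qquad\text{and}\qquad\gamma'(t)\cdot z>0 .$$
In particular, the steps along a segment or ray are pairwise non-parallel.

**Lemma 5.** *Let $P\subset[0,k]^d$ be a polytope, let $b\in\mathbb R^d$, and let $\xi$ be uniform in a translate $C$ of $[0,1]^d$. The steps $z$ along the segment from $\xi$ to $\xi+b$ satisfy*
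$$\mathbb E\sum_z\frac{\|z\|_2^2}{b\cdot z}\le kd .$$

*Proof.* For an edge with vector $z$ and normal cone $N\subset z^\perp$, put
$$\rho(t)=\operatorname{vol}_{d-1}\bigl(N\cap(C+tb)\bigr)/\|z\|_2 .$$
By a change of variables, the segment crosses $N$ with probability $|b\cdot z|\int_0^1\rho(t)\,dt$. So the expectation is at most $\int_0^1\sum_{\text{edges}}\|z\|_2^2\,\rho(t)\,dt$.

Fix $t$ and $i$. A uniformly random line through $C+tb$ in direction $e_i$ meets $N\cap(C+tb)$ with probability $|z_i|\rho(t)$. At such a crossing, the $i$th coordinate of the optimal vertex increases by $|z_i|$. Its total increase along the line is at most $k$. Hence $\sum_{\text{edges}}z_i^2\rho(t)\le k$. Sum over $i$ and integrate over $t$. ∎

**Counting lattice vectors.** For $\rho\ge1$, the number of $z\in\mathbb Z^{d'}$ with $\|z\|_1\le d\rho$ is at most $e^d\bigl(\sum_{n\in\mathbb Z}e^{-|n|/\rho}\bigr)^{d'}\le e^d(3\rho)^{d'}$. This number is therefore at most
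$$(9\rho)^d\ \text{ if }d'=d,\qquad 3(9\rho)^{d-1}\ \text{ if }d'=d-1. \tag{1}$$

**Minkowski sums.** We have $(\sum_jP_j)^c=\sum_jP_j^c$. Each vertex of a sum is uniquely a sum of vertices of the summands, called its *components*. Call the sum *transversal* if no two summands have parallel edges. Along an edge of a transversal sum, exactly one component changes, and it moves along an edge of its summand. For example, the diameter of a zonotope is its number of pairwise non-parallel generators.

## 3. Upper bounds

### 3.1. The upper bounds in Theorem 1

Put $R=k^{1/(d+1)}/9$, so that $(9R)^d=K$ and $k/R=9K$. If $R<1$, then $\delta(d,k)\le kd\le9dK$ by [15]. So assume $R\ge1$.

Let $P$ be a lattice $(d,k)$-polytope and let $u=x(a)$ be any vertex, with $\|a\|_\infty=1$. Let $\xi$ be uniform in $[0,1]^d$. The ray $\xi+ta$, $t\ge0$, gives a walk from $x(\xi)$ to $u$. Since the same $\xi$ can be used for two vertices, it suffices to bound the expected length of this walk.

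If the step $z$ occurs at time $t$, call $t\,a\cdot z=-\xi\cdot z>0$ its *progress*. The total progress is $\xi\cdot(x(\xi)-u)\le kd$. Fix $\eta>0$.

- At most $9dK/\eta$ steps have progress greater than $\eta R$.
- By (1), at most $K$ steps have $\|z\|_1\le dR$.

Call the remaining steps *slow*. Each lies in one of the classes
$$E(l,j)=\bigl\{z\in\mathbb Z^d:\ 2^{l-1}dR<\|z\|_1\le2^ldR,\quad 2^{-j}R<a\cdot z\le2^{1-j}R\bigr\},$$
where $l\ge1$ and $j\in\mathbb Z$.

**Each class contributes few slow steps.** A slow step in $E(l,j)$ occurs before time $\eta2^j$. Apply Lemma 5 with $b=\eta2^ja$. Each such step has $b\cdot z\le2\eta R$ and $\|z\|_2^2\ge\|z\|_1^2/d\ge4^{l-1}dR^2$. Therefore
$$\mathbb E\,\#\{\text{slow steps in }E(l,j)\}\le72\,\eta\,4^{-l}K. \tag{2}$$

**Few classes are large.** Fix $l$, and let $j_0<j_1<\cdots$ index the nonempty classes. Given $s$, put $q=\lfloor s/2\rfloor$ and choose $z^i\in E(l,j_{s-2i})$ for $1\le i\le q$. Then $a\cdot z^{i+1}>2a\cdot z^i$, and $a\cdot z^1>2a\cdot z>0$ for all $z\in E(l,j_s)$. Consequently the vectors
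$$z+\sum_{i\in S}z^i,\qquad z\in E(l,j_s),\quad S\subseteq\{1,\dots,q\},$$
are all distinct, because the scalar product with $a$ determines $S$. Their $\ell_1$-norms are at most $(q+1)2^ldR$. By (1),
$$|E(l,j_s)|\le2^{-q}\bigl((q+1)2^l\bigr)^dK .$$
This is at most $2^{-q/2}K$ once $q\ge Cd(l+\log d)$, for a suitable absolute constant $C$. All these later classes together contain $O(4^{-l}K)$ vectors, and each vector is used at most once.

Apply (2) to the earlier classes. The expected number of slow steps with a given $l$ is then
$$O\bigl((1+\eta d(l+\log d))\,4^{-l}K\bigr). \tag{3}$$
Summing over $l$, the walk has expected length $O\bigl((d/\eta+1+\eta d\log d)K\bigr)$. Taking $\eta=(\log d)^{-1/2}$ gives $O(d\sqrt{\log d}\,K)$.

**The case $k\ge2^{d^3}$.** We may assume that $d$ is large. Take $\eta=1$. By (3), the values $l>\log d$ contribute $O(dK)$ in total.

Let $l\le\log d$, so that $R\ge2^{2ld}$. A nonempty class has $j>-l-\log_2d$, because $a\cdot z\le\|z\|_1$. By (2), the classes with $j\le2ld$ therefore contribute $O(ld\,4^{-l}K)$.

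All vectors in the classes with $j>2ld$ satisfy $0<a\cdot z\le2^{-2ld}R$. Choose $i$ with $|a_i|=1$. Given the other coordinates of $z$, there are at most $2\cdot2^{-2ld}R$ choices for $z_i$. By (1), these classes together contain at most
$$3(9\cdot2^lR)^{d-1}\cdot2\cdot2^{-2ld}R\le2^{-ld}K$$
vectors. Summing over $l$ gives $O(dK)$. ∎

### 3.2. Proof of Theorem 4

Write $|x|=\mathbf 1\cdot x$. We first claim that if $u=x(c)$, $v=x(c')$, and $c_i<c_i'$ for all $i$, then
$$\operatorname{dist}(u,v)\le\min\{kd-|u|,\ |v|\}. \tag{4}$$
Use a small generic translate of the curve $\gamma_i(t)=\min(c_i+t,c_i')$. Its velocity is integral, so every step has $\gamma'\cdot z\ge1$. Put $t_i=c_i'-c_i$. Summing one coordinate at a time gives
$$\sum_z\gamma'\cdot z=\sum_i\bigl(x(\gamma(t_i))_i-u_i\bigr)\le kd-|u| .$$
The other bound in (4) follows by applying $x\mapsto k\mathbf 1-x$.

Now let $u=x(c)$ and $v=x(c')$ be any two vertices, at distance $D$. After perturbing $c$ and reflecting coordinates, we may assume $c_i<c_i'$ for all $i$. Put $\alpha=|u|$ and $\beta=kd-|v|$. By (4),
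$$D\le kd-\alpha,\qquad D\le kd-\beta. \tag{5}$$

Let $\xi$ be uniform in $(-1,0)^d$. A large multiple of $\xi$ lies below $c$, and a large multiple of $\xi+\mathbf 1$ lies above $c'$. So (4) also gives $\operatorname{dist}(x(\xi),u)\le\alpha$ and $\operatorname{dist}(v,x(\xi+\mathbf 1))\le\beta$.

Consider a step $z$ on the segment from $\xi$ to $\xi+\mathbf 1$. It has $|z|\ge1$. Unless $z$ is a unit vector,
$$\frac25|z|+\frac15\,\frac{\|z\|_2^2}{|z|}\ge1 .$$
Indeed, $\|z\|_2^2\ge3$ if $|z|=1$, and $\|z\|_2^2\ge2$ if $|z|=2$, while the case $|z|\ge3$ is clear. At most $d$ steps are unit vectors, and for these the left side equals $3/5$.

Since $\sum_z|z|\le kd$, Lemma 5 bounds the expected number of steps by $(3kd+2d)/5$. Hence
$$D\le\alpha+\beta+(3kd+2d)/5 .$$
Adding both inequalities in (5) gives $3D\le(13k+2)d/5$, which is the first assertion.

For the second assertion, take $T>\|c-c'\|_\infty$. Go from $c$ to $c'$ along $\min(c_i+t,\ c_i'+T-t)$, and return along $\max(c_i'-t,\ c_i-T+t)$, with $0\le t\le T$ each time. Translate this closed curve slightly to make it generic.

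Each coordinate of the curve has one increasing arc and one decreasing arc, both of unit speed. Hence $\sum_z\gamma'\cdot z\le2kd$, and at most $2d$ steps are axis-parallel. For every other step, $\gamma'\cdot z$ is positive and even. So this closed walk through $u$ and $v$ has at most $(k+1)d$ steps. ∎

## 4. The lower bounds in Theorem 1

We take a Minkowski sum of many random polytopes. At each vertex of the sum, most components will have comparable values of a positive linear form $a\cdot x$. These values range over an exponentially large ratio. Crossing that range forces a walk to replace a constant fraction of the components many times.

For bounded $d$, the lower bounds follow from the result of [13] quoted in the introduction. **In this section $d$ is sufficiently large.**

### 4.1. A criterion

Let $\mu$ be a probability measure on a finite set $S\subset\mathbb Z^d$, with $a\cdot x>0$ on $S$. Call $\mu$ *$(n,w)$-good* if its atoms have mass at most $1/n$ and the following two conditions hold.

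- **(G1)** With probability at least $0.95$, the largest and smallest values of $a\cdot x$ among $n$ independent samples have ratio at least $\sqrt n$.
- **(G2)** For almost every $c$, and every halfspace $H=\{x:c\cdot x\ge\theta\}$ with $\mu(H)\le5/n$, there is an interval $J$ of length $w$ such that
$$\mu\{x\in H:\log(a\cdot x)\notin J\}\le0.03/n .$$

**Lemma 6.** *Let $\mu$ be $(n,w)$-good and let $M\ge1000\,d\log|S|$. Let $Q_1,\dots,Q_M$ be independent, each the convex hull of $n$ independent samples from $\mu$. With probability at least $1-2e^{-M/500}$, the following holds.*

*Let $P$ be any transversal sum whose summands include at least $0.9M$ of the $Q_j$. Then every walk in $P$ from an $a$-minimal vertex to an $a$-maximal vertex has at least*
$$M\left(\frac{\log n}{4w}-1\right)$$
*steps in these summands.*

*Proof.* The hyperplanes $(x-y)^\perp$, for $x\ne y$ in $S$, cut space into at most $|S|^{2d}$ open cells. In each cell choose $c$ satisfying (G2). Since $c$ takes distinct values on $S$, we can choose $H$ with $4/n\le\mu(H)\le5/n$. Let $J$ be the corresponding interval.

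The $c$-maximizer $x$ of $Q_j$ satisfies $\log(a\cdot x)\in J$ with probability at least $1-e^{-4}-0.03>0.95$. By Hoeffding's inequality, outside an event of probability at most $(|S|^{2d}+1)e^{-M/200}\le2e^{-M/500}$:

- for every cell, this containment holds for at least $0.9M$ indices $j$;
- the event in (G1) holds for at least $0.9M$ indices $j$.

Each vertex $v$ of $P$ therefore has an interval $J(v)$ of length $w$ that contains $\log(a\cdot x)$ for at least $0.8M$ of its components $x$ in the retained $Q_j$. If $v$ and $v'$ differ in fewer than $0.6M$ of these components, then $J(v)$ and $J(v')$ intersect.

At the two ends of the walk, all components are respectively $a$-minimal and $a$-maximal. Some index is counted at both ends and also satisfies the event in (G1). So the two end intervals contain points at distance at least $\frac12\log n$.

Suppose the walk has $\ell$ steps in the $Q_j$. Cut it into at most $2\ell/M+1$ pieces, each with at most $\lceil M/2\rceil$ such steps. The intervals at consecutive cut points intersect. Hence $w(2\ell/M+2)\ge\frac12\log n$. ∎

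We verify (G2) using a standard property of log-concave distributions.

**Lemma 7.** *Let $t>0$ be a random variable with a log-concave density, or with a log-concave mass function on an interval of positive integers. There is $t_0>0$ such that $\Pr[t\notin[t_0/q,\,qt_0]]\le3/q$ for every integer $q\ge2$.*

*Proof.* The tail $F(s)=\Pr[t>s]$ is log-concave, on the nonnegative reals or integers respectively, and $F(0)=1$. Let $t_0$ be least with $F(t_0)\le1/2$. Then $F(qt_0)\le2^{-q}\le1/q$.

In the continuous case, $F(t_0/q)\ge2^{-1/q}$. In the discrete case, either $t_0<q$ and there is no mass below $t_0/q$, or $F(\lfloor t_0/q\rfloor)\ge F(t_0-1)^{2/q}\ge2^{-2/q}$. In all cases the mass below $t_0/q$ is at most $2/q$. ∎

From now on, $m$ is the power of two with
$$1000\,k^{1/(d+1)}\le m<2000\,k^{1/(d+1)} .$$
Thus $k/m\asymp K$ and $k/m^{d+1}\le1000^{-(d+1)}$. A random summand *clashes* if it has an edge parallel to an edge of another summand.

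### 4.2. The case $k\ge4^{d(d+1)}$

We show that $\delta(d,k)\gtrsim dK$. This case includes all $k\ge2^{d^3}$.

Let $\mu$ be uniform on $\{1,\dots,m\}^d$, and put $a=e_1$ and $n=2^d$. Since $m\geq 4^d$, the atom condition and (G1) are clear.

For (G2), write a sample as $x=\lceil y\rceil$, with $y$ uniform in $(0,m]^d$. If $x\in H$, then $y$ lies in $H'=\{y:c\cdot y\ge\theta-\|c\|_1\}$. The density of $c\cdot y$ is at most $1/(m\|c\|_\infty)$, so
$$\Pr[y\in H']\le\mu(H)+2d/m\le6/n .$$
Conditioned on $y\in H'$, the coordinate $y_1$ has a log-concave density, by the Brunn–Minkowski inequality. Apply Lemma 7 with $q=600$. If $y_1\in[t_0/q,qt_0]$, then $\lceil t_0/q\rceil\le x_1\le q^2\lceil t_0/q\rceil$. So $\mu$ is $(n,2\log600)$-good.

Take $M=\lfloor k/m\rfloor$ random summands. There are at most $2d(3s)^{d-1}$ primitive vectors of $\ell_\infty$-norm $s$, and each has at most $2m/s$ nonzero multiples in $[-m,m]^d$. So two independent differences of samples are nonzero and parallel with probability at most
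$$m^{-2d}\sum_{s=1}^m2d(3s)^{d-1}(2m/s)^2\le3d\,3^dm^{-d}.$$
A given summand therefore clashes with probability at most $Mn^4\cdot3d\,3^dm^{-d}\le2^{-d}$.

With positive probability, at most $0.1M$ summands clash and the conclusion of Lemma 6 holds. Delete the clashing summands. The sum of the others is transversal, lies in $[0,k]^d$, and has diameter $\gtrsim Md\asymp dK$.

### 4.3. The case $d^6\le k<4^{d(d+1)}$

A single coordinate may now take too few values, so we replace $e_1$ by a form with exponentially large coefficients.

Let $N$ be the largest power of two not exceeding $e^{d/2000}$, and let $r=\lfloor d/2\rfloor$. Choose $a_1,\dots,a_r\in\{0,\dots,N-1\}$ with the following property:

> $(*)$ For each $\omega\in\{1,\dots,N-1\}$, at least $r/4$ of the numbers $\omega a_i/N$ are at distance at least $1/4$ from $\mathbb Z$.

For a uniformly random choice, each $i$ qualifies with probability at least $1/2$. So $(*)$ fails with probability at most $Ne^{-r/8}<1$. Put $a_i=N$ for $r<i\le d$.

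For each $\tau\in\{r+1,\dots,d\}$, define a measure $\mu_\tau$ as follows. The coordinates $x_i$ with $i\ne\tau$ are independent and uniform in $\{0,\dots,m-1\}$. The coordinate $x_\tau$ is the unique integer for which $a\cdot x\in\{1,\dots,N\}$. It ranges over an interval of length at most $dm$.

Encode the binary digits of the $x_i$, $i\ne\tau$, as independent uniform signs $\varepsilon_1,\dots,\varepsilon_p$, where $p=(d-1)\log_2m$. The next lemma says that the Chernoff bound is sharp up to a polynomial factor on every level set of $a\cdot x$. Its proof uses Cramér's classical change of measure.

**Lemma 8.** *Let $Y=\sum_lb_l\varepsilon_l$ with all $b_l\ne0$, and put $I(\theta)=\sup_{\lambda\ge0}(\lambda\theta-\log\mathbb Ee^{\lambda Y})$. There is an absolute integer constant $C$ such that, whenever $I(\theta)\le d/1000$ and $t\in\{1,\dots,N\}$,*
$$d^{-C}e^{-I(\theta)}\le N\Pr[Y\ge\theta,\ a\cdot x=t]\le2e^{-I(\theta)} .$$
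*Also, $N\Pr[a\cdot x=t]=1+O(e^{-d/250})$.*

*Proof.* The function $I$ is convex, vanishes for $\theta\le0$, and increases continuously to $p\log2$ on $[0,\sum|b_l|]$.

**Change of measure.** Suppose $\theta\ge0$ and $I(\theta)\le d/500$, and let $\lambda$ attain the supremum. Let $\nu$ be the probability measure with density proportional to $e^{\lambda Y}$. Put $Z=\lambda(Y-\theta)$ and $\beta_l=\lambda b_l$.

Under $\nu$, the signs are independent with means $\tanh\beta_l$, and $Z$ has mean zero. The original measure has density $e^{-I(\theta)-Z}$ with respect to $\nu$. Moreover,
$$I(\theta)=\sum_l(\beta_l\tanh\beta_l-\log\cosh\beta_l)\ge\frac14\sum_l\min(\beta_l^2,1).$$
So at most $d/125$ indices have $|\beta_l|>1$, and $\operatorname{Var}_\nu Z=\sum_l\beta_l^2/\cosh^2\beta_l\le d$.

**Near-independence of $Z$ and $a\cdot x$.** Let $|s|\le1/4$ and $1\le\omega<N$. Since $a\cdot x\equiv\sum_{i\le r}a_ix_i\pmod N$, the expectation $\mathbb E_\nu\exp(\mathrm isZ+2\pi\mathrm i\omega\,a\cdot x/N)$ factors over the signs. Each factor has modulus at most one.

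If $\varepsilon_l$ encodes the lowest digit of $x_i$, its factor has squared modulus
$$1-\frac{\sin^2(s\beta_l+\pi\omega a_i/N)}{\cosh^2\beta_l}.$$
This is at most $0.9$ when $i$ qualifies in $(*)$ and $|\beta_l|\le1$. There are at least $r/4-d/125\ge d/10$ such factors, so the product has modulus at most $e^{-d/200}$. Fourier inversion modulo $N$ gives
$$N\,\mathbb E_\nu\bigl[e^{\mathrm isZ};\ a\cdot x=t\bigr]=\mathbb E_\nu e^{\mathrm isZ}+O(e^{-d/250})\qquad(|s|\le1/4). \tag{6}$$

Taking $s=0$ and $\theta=0$ proves the last assertion of the lemma, and hence the upper bound for $\theta\le0$. For $\theta>0$, the upper bound follows from (6) with $s=0$, because $e^{-Z}\le1$ when $Y\ge\theta$.

**The lower bound.** Define
$$G(y)=\frac12\int_0^\pi\sin s\,\cos(sy)\,ds=\frac{1+\cos\pi y}{2(1-y^2)} .$$
This function is Lipschitz, is at most $1$, and is nonpositive outside $[-1,1]$. Put $L=A\log d$, where $A$ is a large absolute constant. We claim that
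$$\mathbb E_\nu G(Z/L)\gtrsim1/d. \tag{7}$$

Write $Z=\sum_l\beta_l(\varepsilon_l-\tanh\beta_l)$. There are at most $d$ terms with $|\beta_l|>3\log d$. Each has expected absolute value $|\beta_l|/\cosh^2\beta_l=O(d^{-5})$. Deleting them changes the left side of (7) by $O(d^{-4})$.

The remaining sum $Z'$ has independent centered terms bounded by $6\log d$. Expanding the logarithm of each characteristic function gives, for $0\le s\le\pi$,
$$\mathbb E_\nu e^{\mathrm isZ'/L}=\exp\bigl(-vs^2(1+O(1/A))\bigr)=e^{-vs^2}+O\bigl(A^{-1}vs^2e^{-vs^2/2}\bigr),$$
where $v=\operatorname{Var}_\nu Z'/(2L^2)\le d$. Integrate against $\sin s$. The main term contributes $\gtrsim1/(1+v)$, and the error contributes $O(A^{-1}/(1+v))$. For large $A$ this proves (7).

By (6), (7) and the integral formula for $G$,
$$N\,\nu\bigl(|Z|\le L,\ a\cdot x=t\bigr)\ge N\,\mathbb E_\nu\bigl[G(Z/L);\ a\cdot x=t\bigr]\gtrsim1/d .$$
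When $\lambda>0$, changing back to the original measure gives
$$N\Pr[Y\ge\theta-L/\lambda,\ a\cdot x=t]\gtrsim e^{-I(\theta)-L}/d. \tag{8}$$

Finally, suppose $I(\theta)\le d/1000$. Choose $\theta'$ with $I(\theta')=I(\theta)+L$, and let $\lambda'>0$ be its parameter. By the definition of $I$, we have $I(\theta)\ge I(\theta')-\lambda'(\theta'-\theta)$, so $\theta'-L/\lambda'\ge\theta$. Applying (8) at $\theta'$ proves the lower bound. ∎

**Each $\mu_\tau$ is $(N,O(\log d))$-good.** Its atoms have mass $m^{1-d}\le1/N$. Condition (G1) holds because $a\cdot x$ is nearly uniform on $\{1,\dots,N\}$.

For (G2), put $T=c_\tau/N$. The vector $c-Ta$ has $\tau$th coordinate zero, and for almost every $c$ its other coordinates are nonzero. On the support of $\mu_\tau$, the halfspace $H$ therefore has the form $\{Y\ge\theta_0-T\,a\cdot x\}$, with $Y$ as in Lemma 8. For $1\le t\le N$, put
$$f(t)=N\mu_\tau\bigl(H\cap\{a\cdot x=t\}\bigr),\qquad g(t)=e^{-I(\theta_0-Tt)} .$$
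The sequence $g$ is log-concave. Lemma 8, together with monotonicity of the tail in $\theta$, gives
$$d^{-C}\bigl(g(t)-e^{-d/1000}\bigr)\le f(t)\le2\bigl(g(t)+e^{-d/1000}\bigr).$$
Since $\sum_tf(t)\le5$, we get $\sum_tg(t)\le6d^C$.

If $g$ vanishes identically, (G2) is immediate. Otherwise, apply Lemma 7 to the normalization of $g$, with $q=d^{C+1}$. The sum of $f$ outside $[t_0/q,qt_0]$ is at most $36/d+2Ne^{-d/1000}\le0.03$. This is (G2) with $w=2\log q$.

**The polytope.** For each $\tau$, take $M=\lfloor k/(2dm)\rfloor$ independent convex hulls of $N$ samples from $\mu_\tau$. Lemma 6 applies, since $M\gtrsim d^4$ and $d\log|S|=O(d^3)$.

A line contains at most $m$ points of the support of $\mu_\tau$. So a difference of two samples is parallel to a prescribed direction with probability at most $m^{2-d}$. There are at most $k/m$ summands in all. A given one therefore clashes with probability at most
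$$N^4(k/m)\,m^{2-d}\le N^4m^2/1000^{d+1}\le2^{-d},$$
where we used $m<2000\cdot4^d$.

With positive probability, for every $\tau$ at most $0.1M$ summands clash and the conclusion of Lemma 6 holds. Delete the clashing summands and add up the others. Each coordinate width of the sum is at most $2dmM\le k$, so a translate is a lattice $(d,k)$-polytope. Adding the bounds of Lemma 6 over all $\tau$, its diameter is
$$\gtrsim\ dM\cdot\frac{\log N}{\log d}\ \asymp\ \frac{dK}{\log d}.$$

### 4.4. The case $k<d^6$, and Corollary 2

Put $b=\lceil\log_2(k+1)\rceil=O(\log d)$. Any $k$ distinct nonzero vectors in $\{0,1\}^b$ generate a zonotope in $[0,k]^b$ of diameter $k$. Taking products gives $\delta(d,k)\ge k\lfloor d/b\rfloor\gtrsim dK/\log d$. This completes the proof of Theorem 1. ∎

*Proof of Corollary 2.* Here $R=k^{1/(d+1)}/9\ge1$. The $\ell_1$-norms of the generators of a lattice zonotope in $[0,k]^d$ sum to at most $kd$. So at most $k/R=9K$ generators have norm greater than $dR$. By (1), at most $K$ have norm at most $dR$. Hence $\delta_z(d,k)\le10K$, and Theorem 1 applies. ∎

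## 5. Proof of Theorem 3

The counterexample rests on the following polytope.

**Proposition 9.** *There is a lattice $(67,33)$-polytope $P_0$ containing $0$ and $33\cdot\mathbf 1$ such that no edge is axis-parallel and every edge changes the coordinate sum by at most $2$.*

Since $33\cdot67=2211$ is odd, these two corners are at distance at least $1106$. This exceeds half the sum of the coordinate widths.

### 5.1. Eight points in dimension nine

In the following list, the superscript is the coordinate sum:
$$\begin{aligned}
p^0&=(0,0,0,0,0,0,0,0,0), & p^7&=(1,0,2,0,1,0,2,0,1),\\
p^2&=(1,-1,2,0,0,0,0,0,0), & q^5&=(1,0,2,0,1,0,0,1,0),\\
q^2&=(1,0,0,1,0,0,0,0,0), & p^5&=(1,0,2,0,1,-1,2,0,0),\\
p^3&=(1,0,1,0,1,0,0,0,0), & p^4&=(1,0,2,0,0,0,1,0,0).
\end{aligned}$$
Any two of these points differ in at least two coordinates. Write $x^{\rm rev}$ for $x$ with its coordinates reversed. The map $p\mapsto p^7-p^{\rm rev}$ exchanges the two points in each row. On objectives it corresponds to $c\mapsto-c^{\rm rev}$, which preserves the property of being decreasing.

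**Lemma 10.** *Let $c_1\ge\dots\ge c_9$. Call one of the eight points optimal if it maximizes $c$ among them.*

*(a) If $p$ is optimal, then $p_i=0$ whenever $c_i+c_1<0$, and $p_i=p^7_i$ whenever $c_i+c_9>0$.*

*(b) If $c$ is strictly decreasing, the coordinate sums of two optimal points differ by at most $2$.*

*Proof.* (a) By symmetry it suffices to prove the first statement. Optimality of $p^2,q^2,p^3,p^4,p^5,q^5,p^7$ implies, respectively, that $c$ is nonnegative on
$$\begin{gathered}
p^2-p^0=e_1-e_2+2e_3,\qquad q^2-p^0=e_1+e_4,\qquad 2p^3-p^0-p^2=e_1+e_2+2e_5,\\
p^4-p^2=e_2+e_7,\qquad p^5-p^3=e_3-e_6+2e_7,\qquad q^5-p^3=e_3+e_8,\qquad p^7-p^5=e_6+e_9 .
\end{gathered}$$
In each case it follows that $c_1+c_j\ge0$, where $j$ is the last index in the support of the optimal point.

(b) Suppose $p^0$ is optimal. Comparison with $p^2$ gives $c_3<0$, and comparison with $q^2$ gives $c_1+c_j<0$ for $j\ge5$. Together with $c_7<c_6$, these inequalities make $c$ negative on $p^3,p^4,p^5,q^5,p^7$. So none of those points is optimal. The case of $p^7$ is symmetric.

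It remains to exclude a pair with sums $2$ and $5$. If $p\in\{p^2,q^2\}$ and $p'\in\{p^5,q^5\}$, then
$$p^3+p^4-p-p'=(e_i-e_{i+1})+(e_j-e_{j+1})$$
for some $i\in\{2,3\}$ and $j\in\{6,7\}$. Since $c$ is positive on this vector, $p$ and $p'$ are not both optimal. ∎

### 5.2. A graph on 67 vertices

Let $A=\{1,\dots,29\}$, $W=\{30,\dots,38\}$ and $B=\{39,\dots,67\}$. Regard the eight points as vectors of $\mathbb R^{67}$ supported on $W$. On $W$ put
$$\alpha=(21,21,18,17,16,16,13,12,11).$$
Direct inspection gives three facts:

- the entries of $\alpha$ sum to $145=5\cdot29$;
- $\alpha+\alpha^{\rm rev}+p^7=33\cdot\mathbf 1$ on $W$;
- $\alpha+p$ is non-increasing on $W$ for each of the eight points $p$.

There is a simple bipartite graph between $A$ and $W$ with all degrees $5$ on $A$ and degrees $\alpha$ on $W$. Indeed, give the vertices of $W$ consecutive runs of neighbours, going cyclically through $A$. Among all such graphs, choose $\Gamma$ to maximize $\sum_{\{i,j\}\in\Gamma}ij$. It has the following property.

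> **(M)** If $i$ and $i+1$ lie on the same side of $\Gamma$, then $i$ has at least as many neighbours as $i+1$ in every initial segment $L$ of the other side.

Suppose not. Since $\deg i\ge\deg(i+1)$, there is $j\in L$ adjacent to $i+1$ but not to $i$, and there is $j'\notin L$ adjacent to $i$ but not to $i+1$. Exchanging these two neighbours increases the sum by $j'-j>0$, a contradiction.

Let $G$ consist of a clique on $A$, a clique on $B$, the graph $\Gamma$, and the mirror image of $\Gamma$ under $i\mapsto68-i$. Its degree vector is $33\cdot\mathbf 1-p^7$, and it has no edge inside $W$. Let $T$ be the convex hull of the eight points, and put
$$Q=T+\sum_{\{i,j\}\in G}[0,e_i+e_j].$$
This polytope is invariant under $x\mapsto33\cdot\mathbf 1-x^{\rm rev}$.

**Lemma 11.** *If $x$ is the unique maximizer on $Q$ of a strictly decreasing $c$, then $33\ge x_1\ge\dots\ge x_{67}\ge0$.*

*Proof.* The outer inequalities are clear. By symmetry, it suffices to prove $x_i\ge x_{i+1}$ for $i\le37$.

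Obtain $\bar c$ from $c$ by replacing $c_i$ and $c_{i+1}$ with their mean. After perturbing $c$, we may assume $\bar c_i+\bar c_j\ne0$ for all $j$. Let $y$ be a vertex of $Q^{\bar c}$, with component $p$ in $T$. Optimality gives $(c-\bar c)\cdot(x-y)\ge0$, that is, $x_i-x_{i+1}\ge y_i-y_{i+1}$. So it suffices to prove $y_i\ge y_{i+1}$.

The set $L=\{j:\bar c_i+\bar c_j>0\}$ is an initial segment containing both or neither of $i$ and $i+1$. Let $n_h(L)$ count the $G$-neighbours of $h$ in $L$. For $h\in\{i,i+1\}$ we have $y_h=p_h+n_h(L)$. By Lemma 10(a), there are three possibilities.

1. $L\subseteq A$. Then $y_h=n_h(L)$.
2. $L\supseteq A\cup W$. Then $y_h=33-n_h(L^c)$.
3. $A\subsetneq L\subsetneq A\cup W$. Then $y_h=\alpha_h+p_h$ if $h\in W$.

If $i\le28$, the clique on $A$ contributes equally to $y_i$ and $y_{i+1}$, and (M) gives the claim.

If $i=29$, the three possibilities give respectively $y_{29}=|L|\ge y_{30}$, $\ y_{29}=33\ge y_{30}$, and $y_{29}\ge28>22\ge y_{30}$.

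If $30\le i\le37$, use respectively (M), its mirror image, and the fact that $\alpha+p$ is non-increasing. ∎

### 5.3. Proof of Proposition 9

Let $P_0$ be the convex hull of all coordinate permutations of the vertices in Lemma 11. It is a lattice $(67,33)$-polytope. By Lemma 10(a), negative and positive objectives show that it contains $0$ and $33\cdot\mathbf 1$.

By Lemma 11 and the rearrangement inequality, the support functions of $P_0$ and $Q$ agree on the open cone of strictly decreasing objectives. Hence $P_0^c=Q^c$ throughout that cone.

Consider an edge of $P_0$ with vector $z$. The objectives exposing it form a nonempty relatively open subset of $z^\perp$. If all of them have two equal coordinates, then $z$ is parallel to some $e_i-e_j$, and the edge has the required properties.

Otherwise, after permuting coordinates, the edge is $Q^c$ for a strictly decreasing $c$. The generators $e_i+e_j$ of $Q$ are pairwise non-parallel, and none is supported in $W$. So exactly one summand of $Q$ contributes a segment to $Q^c$. Thus $z$ is either $\pm(e_i+e_j)$ or the difference of two optimal points among the eight. In both cases $z$ has at least two nonzero coordinates and, using Lemma 10(b), $|\mathbf 1\cdot z|\le2$. ∎

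### 5.4. Completion of the proof

The sum $P_0+[0,1]^{67}$ is transversal. Its vertices $0$ and $34\cdot\mathbf 1$ are therefore at distance at least $1106+67=1173$.

For general $k\ge34$, write $k=33s+r+1$ with $s\ge1$ and $0\le r\le32$. Put $n=68s$, and index $D=67n$ coordinates by $\{1,\dots,67\}\times\mathbb Z_n$. Consider the $sn$ lines
$$\{(i,\,b+ji):1\le i\le67\},\qquad 0\le j<s,\quad b\in\mathbb Z_n .$$
Each coordinate lies on $s$ lines. Two lines share at most one coordinate, since $|(j-j')(i-i')|<n$. Form the Minkowski sum of:

- a copy of $P_0$ on each line;
- the segments $[0,e_u+e_v]$ for the edges $uv$ of an $r$-regular graph on each column $\{i\}\times\mathbb Z_n$, which exists because $n$ is even and $n>r$;
- the cube $[0,1]^D$.

Edges of different summands have different supports, so the sum is transversal. It is a lattice $(D,k)$-polytope, and the distance from $0$ to $k\mathbf 1$ in it is at least
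$$1106\,sn+\frac{rD}2+D=D\left(\frac{k+1}2+\frac s{134}\right).$$
Superadditivity in the dimension completes the proof of Theorem 3. ∎

## 6. Remaining questions

Theorem 1 leaves a gap of at most $O((\log d)^{3/2})$ when $k<2^{d^3}$. We do not know whether $\delta(d,k)\asymp d\,k^{d/(d+1)}$ holds throughout. For large fixed $k$, Theorems 3 and 4 place $\lim_{d}\delta(d,k)/(kd)$ strictly between $1/2$ and $1$, uniformly in $k$, but do not determine it. Our examples also leave open whether $\delta(d,3)=2d$.
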